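\documentclass[letterpaper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{setup}[theorem]{Set-up}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{theorem}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bN}{\mathbb N}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\sA}{\mathscr A}
\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\sL}{\mathscr L}
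\newcommand{\sO}{\mathscr O}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\divi}{div}

\begin{document}

\title[Boundedness for quotients of smooth families]
{Boundedness results for smooth projective families and their quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14D06, 14D07, 14E05, 14E07, 14E30}
\keywords{Families of manifolds, birational boundedness, Arakelov inequalities, rational quotients}

\begin{abstract}
We prove that smooth polarized families with a fixed base and a fixed Hilbert polynomial are birationally bounded, whatever their variation, if their fibers have good minimal models. For uniruled fibers the same holds for the rational quotients. Given the recently announced proofs of abundance, no restriction on the fibers remains. These results follow from a height inequality, linear in the genus and in the number of bad places, for varieties over function fields that are only locally dominated by varieties with good reduction.
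\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:intro}

The boundedness part of Shafarevich's conjecture asks whether smooth families with a fixed base and fixed numerical invariants depend on finitely many parameters. For families of curves it is due to Parshin \cite{Par68} and Arakelov \cite{Ara71}, and for canonically polarized manifolds to Bedulev--Viehweg \cite{BV00} and Kov\'acs--Lieblich \cite{KL10}. Ascher--Taji \cite{AT24} took up the problem for other fibers. Their most general statement \cite[Thm.~1.5]{AT24} is birational boundedness for families with good minimal models and \emph{maximal variation}. Related results on polarized minimal models are in \cite{DLSZ} and \cite{She26}.

Here we solve the birational boundedness problem with no assumption on the variation, and we allow uniruled fibers.

\begin{theorem}\label{thm:families}
Let $V$ be a smooth quasi-projective variety and $h\in\bQ[x]$. Consider all smooth polarized projective families over $V$ with Hilbert polynomial $h$. Those of their rational quotients that have a good minimal model form a birationally bounded set.
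\end{theorem}

The \emph{rational quotient} of a family is the base of the maximal rationally connected fibration of its generic fiber \cite[IV.5]{Kol96}. It is a variety over $K=\bC(V)$, defined up to birational equivalence. If the fibers are not uniruled, it is the generic fiber itself. We use the following form of \cite[Def.~1.2]{AT24}.

\begin{definition}\label{def:bounded}
A set of $K$-varieties is \emph{birationally bounded} if there is a morphism $\mathcal Y\to W\times V$ of schemes of finite type over $\bC$ such that each member is birational over $K$ to the generic fiber of $\mathcal Y_{\{w\}\times V}\to V$, for some closed point $w\in W$.
\end{definition}

A rational quotient is never uniruled \cite{GHS03}, so the canonical class of a smooth model is pseudo-effective \cite{BDPP13}. According to the recent preprint \cite{HJL26} (see also \cite{OAI26}), every such variety has a good minimal model. With that result, Theorem~\ref{thm:families} applies to all smooth polarized families. None of our proofs relies on these preprints.

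Theorem~\ref{thm:families} is a consequence of a stronger statement, in which smoothness is replaced by a local and birationally invariant condition.

\begin{definition}\label{def:dominated}
Let $P$ be a prime divisor of $V$. A $K$-variety $Q$ is \emph{smoothly dominated at $P$} if there are a smooth projective morphism $X\to\Spec\sO_{V,P}$ with geometrically connected fibers and a dominant rational map $X_K\dashrightarrow Q$ over $K$. We say that $Q$ is \emph{smoothly dominated on $V$} if this holds for every $P$.
\end{definition}

The scheme $X$ may depend on $P$. It may be uniruled, and neither its dimension nor its degree is restricted. We say that a $K$-variety of dimension $r$ has \emph{degree at most $d$} if it is birational over $K$ to a hypersurface of degree at most $d$ in $\bP^{r+1}_K$. This puts no restriction on the coefficients of the equation.

\begin{theorem}\label{thm:height}
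For all $r,d\in\bN$ there is a constant $c=c(r,d)$ with the following property. Let $B$ be a smooth projective variety of dimension $b\geq1$, let $H$ be a very ample divisor and let $V\subseteq B$ be a dense open subset. Let $C$ be the intersection of $b-1$ general members of $|H|$ and set
\[
g=g(C),\qquad s=\#(C\setminus V),\qquad \delta=H^b .
\]
Let $Q$ be a $\bC(B)$-variety of dimension $r$ and degree at most $d$ that has a good minimal model and is smoothly dominated on $V$. Then $Q$ is birational over $\bC(B)$ to the generic fiber of a hypersurface in $B\times\bP^{r+1}$ of bidegree $(\ell,d')$, where
\[
\ell\leq c\cdot(g+s+\delta)\qquad\text{and}\qquad d'\leq c .
\]
In particular, for fixed $V$, these varieties are birationally bounded.
\end{theorem}

The constant does not depend on the base, not even on its dimension. When $B$ is a curve we may take $\delta=2g+1$. The theorem is then an inequality of Szpiro type: some birational model of $Q$ has height at most a constant multiple of $g+s+1$.

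\subsection{Background and an outline of the proof}

The classical approach has two steps. An Arakelov inequality bounds the degree of the map to a coarse moduli space. One then bounds the families that induce a given coarse map, using that the moduli stack is Deligne--Mumford \cite{KL10}. For birational classes there is no such stack. Moreover, the group of birational automorphisms may have infinitely many components and positive dimension, so that one geometric generic fiber can have unboundedly many twisted forms (Example~\ref{ex:degree}). We replace the moduli stack by three arguments.

\subsubsection{Reduction to a finite group}
By Kawamata \cite{Kaw85}, a family with good minimal models is birationally pulled back from one of maximal variation after a finite base change. We show that this can be done equivariantly (Proposition~\ref{prop:twist}). Thus, after stratification, each of our varieties is a twist of a fixed family $Z\to T$ of maximal variation by a torsor under a fixed \emph{finite} group. The proof uses Hanamura's theorem \cite{Han88} to see that the possible descents form an affine space over $\bQ$, in which we take a barycenter.

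\subsubsection{A local Arakelov inequality}
We bound the height of the map to $T$ by the cyclic covering method of Viehweg--Zuo \cite{VZ01}; see \cite{PS17,KT24} for later forms of it. We construct the variation of Hodge structure from $Q$ alone. The smooth covers enter one place at a time, to show that certain iterates of the Higgs field have no pole there (Proposition~\ref{prop:arakelov}).

\subsubsection{Bounding the torsor}
A dominant map from a smooth family to a smooth non-uniruled family stays dominant on special fibers. This bounds the ramification of the torsor by the height just found (Proposition~\ref{prop:curve}). As in Hermite's theorem, the torsor then has a generator of bounded height. The usual construction of versal torsors from a faithful representation \cite[Part~I, \S5]{GMS03} turns that generator into an equation for $Q$.

\subsubsection{Further applications}
For varieties of general type no polarization is needed.

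\begin{corollary}\label{cor:general}
Fix $V$, an integer $r$ and a real number $v$. The $\bC(V)$-varieties of general type of dimension $r$ and volume at most $v$ that are smoothly dominated on $V$ are birationally bounded.
\end{corollary}

This includes all such varieties that have, at every prime divisor of $V$, some birational model with good reduction. It also includes all those that are rational images of the generic fiber of a smooth projective family over $V$.

\subsubsection{Limits of the results}
Theorem~\ref{thm:families} is false up to isomorphism (Example~\ref{ex:iso}). It is also false if the polarization has to be recovered (Example~\ref{ex:pol}). The latter example consists of curves of genus three, so the polarized boundedness of \cite[Def.~3.7]{AT24} does not hold as formulated there. We use no result of \cite{AT24}. Our constant $c$ is not effective, and we make no progress on the rigidity part of Shafarevich's problem.

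\subsection{Structure of the paper}
Section~\ref{sec:twist} contains the reduction to finite groups and Section~\ref{sec:arakelov} the Arakelov inequality. In Section~\ref{sec:curves} we bound the height and the ramification of a twist over a curve. The main results are proved in Section~\ref{sec:proof}. The examples are collected in the appendix.

\section{Variation and twisting by finite groups}\label{sec:twist}

All fields contain $\bC$. A $K$-variety is a geometrically integral projective $K$-scheme, and $K(Q)$ denotes the function field of $Q$. We say that $Q$ has a good minimal model if a desingularization of $Q_{\overline K}$ has one. A smooth family is a smooth projective morphism with geometrically connected fibers.

\subsection{Fields of definition}

Let $L$ be finitely generated over $\bC$ and let $Q$ be an $L$-variety. An algebraically closed subfield $k\subseteq\overline L$ is a \emph{closed field of definition} if $Q_{\overline L}$ is birational to the base change of a $k$-variety. The variation is maximal if $\overline L$ is the only such field.

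\begin{fact}[{\cite[Lem.~7.1, Thm.~7.2]{Kaw85}}]\label{fact:field}
If $Q$ has a good minimal model, it has a unique minimal closed field of definition.
\end{fact}

\begin{fact}[{\cite[Thms.~2.1, 2.2]{Han88}}]\label{fact:bir}
Let $k$ be algebraically closed. A non-uniruled $k$-variety has a smooth projective model $Z_0$ with the following property. The reduced subscheme $\Bir(Z_0)$ of the Hilbert scheme of $Z_0\times Z_0$ that parametrizes graphs of birational self-maps is a group scheme, locally of finite type over $k$, whose identity component is an abelian variety.
\end{fact}

\begin{lemma}\label{lem:barycenter}
Assume that $Q$ has a good minimal model, and let $k$ be its minimal closed field of definition. Let $\Gamma=\Gal(\overline L/L)$ act on $\overline L(Q)=L(Q)\otimes_L\overline L$. Then $\Gamma$ preserves $k$, and there is a $\Gamma$-stable subfield $F\subseteq\overline L(Q)$, finitely generated over $k$, such that
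\begin{equation}\label{eq:form}
\overline L(Q)=\Frac(F\otimes_k\overline L).
\end{equation}
\end{lemma}

\begin{proof}
The first assertion follows from the uniqueness in Fact~\ref{fact:field}. Let $\mathcal S$ be the set of subfields $F$, finitely generated over $k$, that satisfy \eqref{eq:form}. It is non-empty and $\Gamma$ acts on it. The orbits are finite, because every element of $\overline L(Q)$ has a finite orbit.

Fix $F\in\mathcal S$ and a model $Z_0$ of $F/k$ as in Fact~\ref{fact:bir}. Let $A$ be the identity component of $\Bir=\Bir(Z_0)$. We identify $\Bir(\overline L)$ with the group of $\overline L$-automorphisms of $\overline L(Q)$.

Two $k$-varieties that become birational over $\overline L$ are birational over $k$, by specialization. Hence $\Bir(\overline L)$ acts transitively on $\mathcal S$, and the stabilizer of $F$ is $\Bir(k)$. Every component of $\Bir$ has a $k$-point, so $\Bir(\overline L)=A(\overline L)\cdot\Bir(k)$. It follows that $\mathcal S$ is a principal homogeneous space under $A(\overline L)/A(k)$. This group is divisible because $\overline L$ is algebraically closed, and torsion-free because $k$ is. Thus $\mathcal S$ is an affine space over $\bQ$.

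We check that $\Gamma$ normalizes $A(\overline L)$. For $\gamma\in\Gamma$, the group $\gamma A(\overline L)\gamma^{-1}$ is the group of points of the conjugate abelian variety $A^\gamma_{\overline L}$, which acts rationally on $(Z_0)_{\overline L}$. By generic flatness, a dense open subset of $A^\gamma_{\overline L}$ maps to $\Bir_{\overline L}$, necessarily into one connected component. Every point of $A^\gamma_{\overline L}$ is a difference of two points of this open subset, and therefore lies in $A(\overline L)$.

Since $A(k)$ is the kernel of the action of $A(\overline L)$ on $\mathcal S$, it is also normalized by $\Gamma$. So $\Gamma$ acts on $\mathcal S$ by affine transformations. The barycenter of any orbit is a fixed point.
\end{proof}

\subsection{Twists of a family of maximal variation}

\begin{setup}\label{setup:G}
Let $G$ be a finite group and $p:Z\to T$ a $G$-equivariant surjective morphism of smooth complex projective varieties, with connected fibers and of relative dimension $r$. We assume that $G$ acts faithfully on $Z$, and that the generic fiber of $p$ has a good minimal model and maximal variation. The action on $T$ need not be faithful, and $T$ may be a point.
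\end{setup}

\begin{definition}\label{def:twist}
Let $T^\circ\subseteq T$ be a $G$-stable dense open subset over which $p$ is smooth. A \emph{twisting datum} in $T^\circ$ over a field $K$ is a pair $(K',t)$, where $\Spec K'\to\Spec K$ is a $G$-torsor and $t:\Spec K'\to T^\circ$ is $G$-equivariant. The algebra $K'$ need not be a field. Set $Z_t=Z\times_T\Spec K'$. The associated \emph{twist} is the smooth $K$-variety $Z_t/G$.
\end{definition}

By Galois descent, $(Z_t/G)_{K'}=Z_t$ as schemes with $G$-action.

\begin{proposition}\label{prop:twist}
Let $\mathcal Q\to M$ be a smooth family over a complex variety, whose generic fiber has a good minimal model. There are $G$ and $p:Z\to T$ as in Set-up~\ref{setup:G} with the following property. For every $T^\circ$ as in Definition~\ref{def:twist} there is a dense open subset $M^\circ\subseteq M$ such that, for every field $K$ and every $x\in M^\circ(K)$, the fiber $\mathcal Q_x$ is birational over $K$ to a twist with datum in $T^\circ$.
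\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:barycenter} to the generic fiber $Q$ over $L=\bC(M)$. Choose a finite $\Gamma$-stable set $y$ of generators of $F/k$. Choose a $\Gamma$-stable subfield $k_0\subseteq k$, finitely generated over $\bC$, such that $k=\overline{k_0}$ and the ideal of $k$-relations among the elements of $y$ is defined over $k_0$. Then $F_0=k_0(y)$ is $\Gamma$-stable and $F=\Frac(F_0\otimes_{k_0}k)$.

The group $\Gamma$ acts on $F_0$ through a finite group $G$ of automorphisms. Let $L'/L$ be the corresponding Galois extension. Then $k_0\subseteq L'$ and $F_0\subseteq L'(Q)$. The $G$-equivariant inclusion
\begin{equation}\label{eq:descent}
\Frac(F_0\otimes_{k_0}L')\subseteq L'(Q)
\end{equation}
becomes an equality after tensoring with $\overline L$ over $L'$, by \eqref{eq:form}. So it is an equality.

Let $p:Z\to T$ be an equivariant smooth projective model of $k_0\subseteq F_0$. Its geometric generic fiber has a good minimal model over $\overline L$, hence over $k$ by specialization. Its variation is maximal because $k$ is minimal.

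Now spread out \eqref{eq:descent}. Over a dense open subset $M^\circ$ we obtain a $G$-torsor $M'\to M^\circ$, an equivariant morphism $M'\to T^\circ$, and an equivariant map $\mathcal Q\times_MM'\dashrightarrow Z\times_TM'$ that is birational on every fiber. We pull back by $x$ and take quotients by $G$.
\end{proof}

\section{A local form of the Arakelov inequality}\label{sec:arakelov}

In this section and the next, $C$ is a smooth projective curve of genus $g$, $K=\bC(C)$, and $S\subset C$ is a finite set. We put
\[
\chi=\max\{0,\,2g-2+\#S\}.
\]
For $v\in C$ we denote by $z_v$ a uniformizer at $v$, and by $D(v)$ the coefficient of $v$ in a divisor $D$.

\subsection{Logarithmic orders of pluricanonical forms}

\begin{notation}\label{not:lattice}
Let $F$ be a finitely generated field extension of $K$. A \emph{vertical valuation} of $F$ is a divisorial valuation $w$ of $F/\bC$ that is non-trivial on $K$. It lies over a point $v\in C$. Let
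\[
\Lambda_w\subset\Omega^1_{F/K}
\]
be the $\sO_w$-module generated by the forms $\dlog u$, for $u\in F^\times$.

Suppose that $x_1,\dots,x_n\in\sO_w^\times$ reduce to a transcendence basis of the residue field over $\bC$. Since $w(z_v)\neq0$, the forms $\dlog z_v,\dlog x_1,\dots,\dlog x_n$ are a basis of the logarithmic differentials of $\sO_w$ over $\bC$. So the $\dlog x_i$ are a basis of $\Lambda_w$. On a model of $F$ with normal crossing fibers on which $w$ appears as a divisor, $\Lambda_w$ is the stalk of the sheaf of relative logarithmic differentials. If $w'$ extends $w$ to a finite extension of $F$, the same $x_i$ can be used, and therefore
\begin{equation}\label{eq:lattice}
\Lambda_{w'}=\Lambda_w\otimes_{\sO_w}\sO_{w'} .
\end{equation}
Replacing $K$ by a finite extension inside $F$ does not change $\Lambda_w$.
\end{notation}

\begin{definition}\label{def:order}
Let $Q$ be a smooth $K$-variety of dimension $r$, let $\sigma\in H^0(Q,\omega_Q^N)$ with $N>0$, and let $D$ be a divisor on $C$. We write $\sigma\succeq D$ if
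\[
z_v^{-D(v)}\sigma\in\big(\textstyle\bigwedge^r\Lambda_w\big)^{\otimes N}
\]
for every finitely generated field extension $F$ of $K(Q)$, every $v\in C$, and every vertical valuation $w$ of $F$ over $v$.
\end{definition}

\subsection{Hodge bundles}

Let $h:W\to C$ be a surjective morphism from a smooth projective variety. Assume that it is smooth outside a finite set $\Sigma$, and that $\Delta=(h^{-1}\Sigma)_{\mathrm{red}}$ has simple normal crossings. The fibers need not be connected. For a fixed $r$ set
\[
\sE^q(W)=R^qh_*\Omega^{r-q}_{W/C}(\log\Delta).
\]
The connecting maps of the sequences
\begin{equation}\label{eq:logseq}
0\to h^*\omega_C(\Sigma)\otimes\Omega^{j-1}_{W/C}(\log\Delta)\to\Omega^j_W(\log\Delta)\to\Omega^j_{W/C}(\log\Delta)\to0
\end{equation}
define the Higgs field $\theta:\sE^q(W)\to\sE^{q+1}(W)\otimes\omega_C(\Sigma)$. Enlarging $\Sigma$ does not change $\sE^q(W)$.

\begin{fact}\label{fact:hodge}
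In this situation:
\begin{enumerate}
\item The sheaves $\sE^q(W)$ are locally free. They are the graded pieces of the Hodge filtration on the Deligne extension of $R^rh_*\bC$ with residues in $[0,1)$; see \cite[Thm.~2.11]{Ste77}.
\item An invertible subsheaf of $\sE^q(W)$ that is annihilated by $\theta$ has degree at most zero; see \cite[\S1]{VZ01} and \cite{Zuo00}.
\item If $\pi:W\to W_1$ is a surjective morphism over $C$ between two such varieties, then $\pi^*:\sE^q(W_1)\to\sE^q(W)$ is a split injection that commutes with $\theta$.
\end{enumerate}
The third statement follows from the first. Indeed, over a dense open subset of $C$, the map $\pi^*$ is an injection of polarizable variations of Hodge structure. It therefore splits, and Deligne extensions are functorial.
\end{fact}

\subsection{The inequality}

\begin{proposition}\label{prop:arakelov}
Let $Q$ be a smooth $K$-variety of dimension $r$ that is smoothly dominated on $C\setminus S$. If $0\neq\sigma\in H^0(Q,\omega^N_Q)$ and $\sigma\succeq D$, then
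\[
\deg D\leq N(r\chi+1).
\]
\end{proposition}

\begin{proof}
Let $a$ be an integer with $Na<\deg D$. It suffices to show that $a\leq r\chi$. Choose a divisor $D_0$ of degree $a$. For large $j$ there is $u\in K^\times$ with $j(D-ND_0)+\divi(u)\geq0$. Replacing $\sigma$ by $u\sigma^j$ and $N$ by $jN$, we may assume that
\begin{equation}\label{eq:normalized}
\sigma\succeq ND_0 .
\end{equation}

Choose a finite field extension $F_1/K(Q)$ and $\eta\in\Omega^r_{F_1/K}$ with $\eta^{\otimes N}=\sigma$. Let $W_1\to C$ be a model of $F_1$ as in Fact~\ref{fact:hodge}. The form $\eta$ is regular on the generic fiber, since its $N$-th power is. By \eqref{eq:normalized}, the form
\[
\eta_v:=z_v^{-D_0(v)}\eta
\]
is logarithmic along every component of the fiber over $v$. So $\eta$ is a non-zero global section of $\sE^0(W_1)(-D_0)$.

\begin{claim}\label{claim:nopoles}
For every $q$, the iterate $\theta^q(\eta)$ is a global section of
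\[
\sE^q(W_1)\otimes\omega_C(S)^{\otimes q}(-D_0).
\]
\end{claim}

Assume the claim, and let $q\leq r$ be the largest integer with $\theta^q(\eta)\neq0$. Then $\omega_C(S)^{\otimes(-q)}(D_0)$ injects into the kernel of $\theta$. Fact~\ref{fact:hodge}(2) gives $a\leq q(2g-2+\#S)\leq r\chi$, as required.

\smallskip\noindent
\emph{Proof of Claim~\ref{claim:nopoles}.}
At points of $S$ the claim holds because $\theta$ has logarithmic poles. Let $v\notin S$. Over a Zariski neighborhood $C_0$ of $v$ there is a smooth family $f:X\to C_0$ with a dominant rational map $X_K\dashrightarrow Q$. We shrink $C_0$ around $v$ whenever necessary.

The pullback of $\Omega^r_{K(Q)/K}$ spans a line in $\Omega^r_{K(X)/K}$. Let
\[
\sL\subseteq\Omega^r_{X/C_0}
\]
be the saturated subsheaf with this generic stalk. It is reflexive of rank one, hence invertible, and it is a subbundle in codimension one. The pullback of $z_v^{-ND_0(v)}\sigma$ is a regular section of $\sL^N$. Along horizontal divisors this holds because $X_K\dashrightarrow Q$ is defined in codimension one. Along vertical divisors it is \eqref{eq:normalized}.

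Let $h:W\to C$ be a model, as in Fact~\ref{fact:hodge}, of a compositum of $K(X)$ and $F_1$ over $K(Q)$. We choose it so that there are morphisms $\pi:W\to W_1$ and $\tau:h^{-1}(C_0)\to X$, and we now work over $C_0$. The form $\pi^*\eta_v$ is a rational section of $\tau^*\sL$ whose $N$-th power is regular. So it is regular, and it defines a map $\tau^*\sL^{-1}\to\sO_W$.

Together with the pullback of forms, this map sends the pullback of the sequence
\[
0\to f^*\omega_{C_0}\otimes\Omega^{j-1}_{X/C_0}\otimes\sL^{-1}\to\Omega^j_X\otimes\sL^{-1}\to\Omega^j_{X/C_0}\otimes\sL^{-1}\to0
\]
to the sequence \eqref{eq:logseq}. Set $\sF^q=R^qf_*(\Omega^{r-q}_{X/C_0}\otimes\sL^{-1})$. We obtain connecting maps
\[
\vartheta:\sF^q\to\sF^{q+1}\otimes\omega_{C_0},
\]
which have no poles, and maps $\rho:\sF^q\to\sE^q(W)$ with $\theta\circ\rho=\rho\circ\vartheta$. The inclusion of $\sL$ is a section $\iota$ of $\sF^0$, and $\rho(\iota)=\pi^*\eta_v$. Therefore
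\[
\pi^*\theta^q(\eta_v)=\rho\big(\vartheta^q(\iota)\big)
\]
is a regular section of $\sE^q(W)\otimes\omega_C^{\otimes q}$ at $v$. By Fact~\ref{fact:hodge}(3), $\theta^q(\eta_v)$ is a regular section of $\sE^q(W_1)\otimes\omega_C^{\otimes q}$ at $v$. Since $\theta$ is $\sO_C$-linear, this proves the claim, and with it the proposition.
\end{proof}

\section{Bounding twisting data over curves}\label{sec:curves}

We work in Set-up~\ref{setup:G}. Fix a very ample line bundle $\sA$ on $T$ with $\gamma^*\sA\simeq\sA$ for all $\gamma\in G$.

\subsection{A pluricanonical form on the fixed family}

\begin{fact}[{\cite[Thm.~0.3, Lem.~6.1]{AK00}}]\label{fact:AK}
There are a generically finite surjection $\nu:T'\to T$ from a smooth projective variety and a normal projective modification $Z'$ of the main component of $Z\times_TT'$, such that $p':Z'\to T'$ is weakly semistable. That is, $p'$ is toroidal and equidimensional, its fibers are reduced, and the boundary of $Z'$ is the preimage of the boundary of $T'$. Moreover, $Z'$ has rational Gorenstein singularities.
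\end{fact}

The boundary of $T'$ pulls back to the reduced boundary of $Z'$. Hence $\omega_{Z'/T'}$ is the determinant of the locally free sheaf of relative logarithmic differentials. \'Etale locally it is thus generated by a form $\dlog u_1\wedge\dots\wedge\dlog u_r$.

\begin{lemma}\label{lem:section}
For some $m>0$ there is a non-zero section
\[
\xi\in H^0\big(Z',\,\omega^m_{Z'/T'}\otimes(\nu\circ p')^*\sA^{-1}\big).
\]
\end{lemma}

\begin{proof}
A desingularization of $Z'$ has the same direct images of pluricanonical sheaves as $Z'$. The generic fiber of $p'$ has a good minimal model and maximal variation. By \cite[Thm.~1.1]{Kaw85}, $\det p'_*\omega^i_{Z'/T'}$ is big for some $i$. By \cite[Thm.~3.5]{Vie83}, some non-zero sheaf $p'_*\omega^i_{Z'/T'}$ is then big. Thus, for some $j>0$, the sheaf
\[
\big(\Sym^jp'_*\omega^i_{Z'/T'}\big)^{**}\otimes\nu^*\sA^{-1}
\]
is generically generated by global sections. Multiplication of sections gives a non-zero $\xi$, with $m=ij$, over the complement of a subset of codimension at least two in $T'$. It extends because $p'$ is equidimensional and $Z'$ is normal.
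\end{proof}

\begin{setup}\label{setup:open}
Let $T^\circ\subseteq T$ be a $G$-stable dense open subset with the following properties.
\begin{enumerate}
\item The morphism $p$ is smooth over $T^\circ$, and $p'$ is smooth over $\nu^{-1}(T^\circ)$.
\item For every geometric point $t'$ of $\nu^{-1}(T^\circ)$, the map $Z'_{t'}\to Z_{\nu(t')}$ is birational and $\xi|_{Z'_{t'}}\neq0$.
\item No element $\gamma\neq1$ of $G$ fixes pointwise a fiber of $p$ over $T^\circ$.
\end{enumerate}
Every sufficiently small $T^\circ$ has these properties. For the third we use that $G$ acts faithfully on $Z$. By the second, no fiber over $T^\circ$ is uniruled.
\end{setup}

\subsection{Specialization of dominant maps}

\begin{lemma}\label{lem:specialize}
Let $X$ and $Y$ be smooth families over a smooth curve, and let $\psi:X\dashrightarrow Y$ be a dominant rational map over that curve. If a closed fiber $Y_v$ is not uniruled, then the restriction $X_v\dashrightarrow Y_v$ is dominant.
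\end{lemma}

\begin{proof}
Resolve $\psi$ by blowing up smooth centers. This gives $\beta:\widetilde X\to X$ and a surjective morphism $\widetilde\psi:\widetilde X\to Y$. The fibers of $\beta$ are rationally chain connected.

Let $y\in Y_v$ be very general, so that no rational curve of $Y_v$ passes through $y$. Choose $\tilde x\in\widetilde\psi^{-1}(y)$. The fiber of $\beta$ through $\tilde x$ is then contracted to $y$. This fiber meets the strict transform of $X_v$, which surjects onto $X_v$. So the image of the strict transform contains every very general point of $Y_v$.
\end{proof}

\subsection{Height and ramification}

Let $(K',t)$ be a twisting datum in $T^\circ$ over $K=\bC(C)$. Let $C'\to C$ be the normalization of $C$ in $K'$; it may be disconnected. Then $t$ extends to an equivariant morphism $t:C'\to T$. We put
\[
\hgt(t)=\frac{\deg t^*\sA}{|G|}.
\]

\begin{proposition}\label{prop:curve}
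In Set-up~\ref{setup:open}, assume that the twist $Q=Z_t/G$ is smoothly dominated on $C\setminus S$. Then:
\begin{enumerate}
\item $\hgt(t)\leq m(r\chi+1)$.
\item The cover $C'\to C$ is unramified at every point of $t^{-1}(T^\circ)$ that does not lie over $S$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Choose a finite Galois extension $K''/K$ that contains a field factor of $K'$ and over which the corresponding point of $T$ lifts to a point $t'\in T'(K'')$. Let $\lambda:C''\to C$ be the associated cover, of degree $e$, and let $\varphi:C''\to T'$ extend $t'$. Let $\alpha$ be a non-zero rational section of $\varphi^*\nu^*\sA$, with divisor $D''$. Since the class of $\sA$ is $G$-invariant, $\deg D''=e\cdot\hgt(t)$.

The smooth $K''$-varieties $Q_{K''}$ and $Z'_{t'}$ are birational. So $\sigma''=\alpha\cdot\xi|_{Z'_{t'}}$ is a non-zero element of $H^0(Q_{K''},\omega^m)$. We claim that
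\begin{equation}\label{eq:upstairs}
\sigma''\succeq D''.
\end{equation}
Let $w$ be a vertical valuation of a finitely generated extension of $K''(Q)$, over a point $v''\in C''$. By the valuative criterion of properness we obtain a morphism $\Spec\sO_w\to Z'$ lying over $\varphi$. By the remark after Fact~\ref{fact:AK} and by \eqref{eq:lattice}, a local generator of $\omega_{Z'/T'}$ pulls back to an element of $\bigwedge^r\Lambda_w$. Moreover, $z_{v''}^{-D''(v'')}\alpha$ generates $\varphi^*\nu^*\sA$ at $v''$, and $\xi$ is regular. This proves \eqref{eq:upstairs}.

By transport of structure, $\gamma\sigma''\succeq\gamma D''$ for every $\gamma\in\Gal(K''/K)$. The product of these conjugates is a non-zero form $\sigma\in H^0(Q,\omega^{me}_Q)$. The sum of the divisors $\gamma D''$ is $\lambda^*D$, where $D=\lambda_*D''$. Thus $\sigma\succeq\lambda^*D$ over $C''$. Extending valuations to a compositum with $K''$ and using \eqref{eq:lattice}, we find that $\sigma\succeq D$ over $C$. Proposition~\ref{prop:arakelov} now gives
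\[
e\cdot\hgt(t)=\deg D\leq me(r\chi+1).
\]

(2) Let $v'\in t^{-1}(T^\circ)$ lie over $v\notin S$, and let $\gamma\in G$ fix $v'$. Choose a smooth family $X$ near $v$ with a dominant map $X_K\dashrightarrow Q$. Its base change is a $G$-equivariant rational map
\[
X\times_CC'\dashrightarrow Z\times_TC',
\]
dominant over every component of $C'$. Both sides are smooth families near $v'$. By Lemma~\ref{lem:specialize}, the induced map $X_v\dashrightarrow Z_{t(v')}$ is dominant. It commutes with $\gamma$, which acts trivially on $X_v$. So $\gamma$ fixes $Z_{t(v')}$ pointwise, and $\gamma=1$ by Set-up~\ref{setup:open}(3).
\end{proof}

\section{Boundedness for families: Proof of Theorem~\ref{thm:height}}\label{sec:proof}

\subsection{Equations for twists}

We keep Set-up~\ref{setup:G}. Let $\bA=\bC^G$ be the regular representation of $G$.

\begin{lemma}\label{lem:equation}
There are a $G$-stable dense open subset $O\subseteq T\times\bA$, an integer $d'$ and a $G$-invariant morphism
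\[
\Phi:O\longrightarrow\big|\sO_{\bP^{r+1}}(d')\big|
\]
with the following property. Let $K$ be any field, let $\Spec K'$ be a $G$-torsor over $K$, and let $o=(t,u):\Spec K'\to O$ be equivariant. Then $Z_t/G$ is birational over $K$ to the hypersurface defined by the $K$-point $\Phi(o)$.
\end{lemma}

\begin{proof}
The group $G$ acts freely on a dense open subset $O$ of $T\times\bA$, and we may assume that $p$ is smooth over its image in $T$. Then $(Z\times_TO)/G\to O/G$ is a smooth family. An equivariant $o$ descends to a $K$-point of $O/G$, and the fiber over this point is $Z_t/G$. The generic fiber of the family is birational to a hypersurface. After shrinking $O$, this birational equivalence spreads out to all fibers.
\end{proof}

We view $T\times\bA$ inside $T\times(\bP^1)^G$, with $T$ embedded by $\sA$. After shrinking $O$, we may assume that $\Phi$ is given by multihomogeneous forms that have no common zero on $O$. We now fix $T^\circ$ as in Set-up~\ref{setup:open}, contained in the image of $O$. We also fix $k\in\bN$ such that $T\setminus T^\circ$ is cut out by sections of $\sA^k$. None of these choices involves a base $B$.

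\begin{notation}\label{not:height}
Let $B,H,V$ be as in Theorem~\ref{thm:height}, and put $K=\bC(B)$. For a finite \'etale $K$-algebra $K'$, let $\pi:B'\to B$ be the normalization of $B$ in $K'$. For a general complete intersection curve $C$, the curve $C'=\pi^{-1}(C)$ is smooth and lies in the smooth locus of $B'$. A $K'$-point $y$ of a projective space is a rational map from $B'$. For general $C$ we put
\[
\hgt(y)=\frac{\deg\,(y|_{C'})^*\sO(1)}{[K':K]} .
\]
If $y$ is a $K$-point, this number does not depend on $K'$.
\end{notation}

\begin{proposition}\label{prop:twistbound}
There is a constant $c$, independent of $B$, $H$ and $V$, such that the conclusion of Theorem~\ref{thm:height} holds for every twist $Q=Z_t/G$ over $\bC(B)$ that has its datum in $T^\circ$ and is smoothly dominated on $V$.
\end{proposition}

\begin{proof}
Put $e=|G|$. We proceed in four steps.

\smallskip\noindent
\emph{Step 1: Restriction to a curve.}
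Over a dense open subset $B^\circ\subseteq V$, the cover $\pi$ is a $G$-torsor and $t$ is a morphism to $T^\circ$. There $Q$ extends to a smooth family, which is obtained by twisting fiber by fiber. For each of the finitely many prime divisors $P$ in $V\setminus B^\circ$, spread out a cover as in Definition~\ref{def:dominated} to a neighborhood of the generic point of $P$. Over a dense open subset of $B^\circ$, all these covers dominate the twisted family fiberwise.

A general curve $C$ meets this open subset and avoids any given subset of codimension two. So the restriction of $(K',t)$ to $C$ is a twisting datum whose twist is smoothly dominated on $C\cap V$. Proposition~\ref{prop:curve}(1) gives
\begin{equation}\label{eq:ht}
\hgt(t)\leq m\big(r(2g+s)+1\big).
\end{equation}
At most $ke\cdot\hgt(t)$ points of $C'$ are mapped outside $T^\circ$. By Proposition~\ref{prop:curve}(2), the cover $C'\to C$ has at most $s+ke\cdot\hgt(t)$ branch points. The Riemann--Hurwitz formula gives
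\begin{equation}\label{eq:genus}
\tfrac1e\deg K_{C'}\leq 2g-2+s+ke\cdot\hgt(t).
\end{equation}

\smallskip\noindent
\emph{Step 2: Generators of small height.}
Let $B''\to B'$ be a desingularization that is an isomorphism over the smooth locus, and let $\pi'':B''\to B$ be the induced map. By Koll\'ar's vanishing theorem \cite[Thm.~2.1]{Kol86}, we have $H^i(B,\pi''_*\omega_{B''}(jH))=0$ for $i,j>0$. By Castelnuovo--Mumford regularity, $\pi''_*\omega_{B''}((b+1)H)$ is globally generated.

Choose a global section $\zeta_0$ of this sheaf that is non-zero on every component of $B''$. Let $E\subset K'$ be the $\bC$-vector space of ratios $\zeta/\zeta_0$, where $\zeta$ runs over all global sections. Then $E$ spans $K'$ over $K$. By adjunction,
\[
\big(K_{B''}+(b+1)\pi''^*H\big)\cdot C'=\deg K_{C'}+2e\delta .
\]
So, for all $u\in E$ and $\gamma\in G$, we have
\begin{equation}\label{eq:hu}
\hgt(\gamma u)=\hgt(u)\leq\tfrac1e\deg K_{C'}+2\delta .
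\end{equation}

\smallskip\noindent
\emph{Step 3: The equation.}
Each $u\in K'$ defines an equivariant point $\tilde u=(\gamma u)_{\gamma\in G}\in\bA(K')$. Since $K'\otimes_KK'\simeq(K')^G$, the vectors $\tilde u$ with $u\in E$ span $\bA(K')$ over $K'$. They form a $\bC$-vector space, so they are Zariski dense in $\bA$ over every field factor of $K'$. As $T^\circ$ lies in the image of $O$, the point $o=(t,\tilde u)$ lies in $O(K')$ for general $u\in E$.

By Lemma~\ref{lem:equation}, $Q$ is birational over $K$ to the hypersurface $\Phi(o)$, which has degree $d'$. If $c_1$ bounds the degrees of the forms defining $\Phi$, then
\[
\hgt(\Phi(o))\leq c_1\Big(\hgt(t)+\sum_{\gamma\in G}\hgt(\gamma u)\Big).
\]
Combining this with \eqref{eq:ht}, \eqref{eq:genus}, \eqref{eq:hu} and $\delta\geq1$, we obtain
\[
\ell:=\hgt(\Phi(o))\leq c\cdot(g+s+\delta).
\]
Here $c$ depends only on $c_1,m,r,k$ and $e$, and we may enlarge it so that $c\geq d'$.

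\smallskip\noindent
\emph{Step 4: Clearing denominators.}
The coefficients of $\Phi(o)$ are sections of a line bundle $\sO_B(R)$ without common divisorial zeros, where $R$ is effective and $R\cdot H^{b-1}=\ell$. A prime divisor of degree $j$ lies in a member of $|jH|$, as one sees from a finite linear projection $B\to\bP^b$. So $\ell H-R$ is linearly equivalent to an effective divisor. Multiplying by its equation, we may take the coefficients in $H^0(B,\ell H)$. They define a hypersurface of bidegree $(\ell,d')$ in $B\times\bP^{r+1}$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:height}]
The variety $Q$ is birational to the hypersurface given by a $K$-point $x$ of $\coprod_{j\leq d}|\sO_{\bP^{r+1}}(j)|$. We show, by Noetherian induction on closed subsets $M$ of this scheme, that one constant works for all $B,H,V,Q$ with $x\in M(K)$. It suffices to treat an irreducible $M$, and we may replace it by any dense open subset.

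Geometric integrality is a constructible condition. So we may assume that the generic hypersurface over $M$ is geometrically integral. After shrinking $M$, we may assume that $M$ is smooth and that the universal hypersurface is fiberwise birational to a smooth family $\mathcal Q\to M$.

If no $x$ as in the theorem lies in $M$, there is nothing to prove. Otherwise a good minimal model of $\mathcal Q_x$ spreads out, and some closed fiber has a good minimal model. In a smooth family over a smooth connected base, this implies that the total space has a good minimal model over the base \cite[Thm.~1.2]{HMX18}. In particular the generic fiber has one.

Proposition~\ref{prop:twist} now provides $G$ and $Z\to T$. Choose $T^\circ$ as after Lemma~\ref{lem:equation}, and let $M^\circ$ be the corresponding open subset. For $x\in M^\circ(K)$, the variety $Q$ is birational to a twist with datum in $T^\circ$. Proposition~\ref{prop:twistbound} completes the induction.

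For the last assertion, fix $B$ and $H$. Let $W$ be the disjoint union of the finitely many linear systems on $B\times\bP^{r+1}$ that can occur, and let $\mathcal Y$ be the universal hypersurface, restricted to $V$.
\end{proof}

\begin{lemma}\label{lem:quotient}
For every $h\in\bQ[x]$ there is $d\in\bN$ such that, over any field $K\supseteq\bC$, the rational quotient of a smooth polarized $K$-variety with Hilbert polynomial $h$ has degree at most $d$.
\end{lemma}

\begin{proof}
By Matsusaka's theorem \cite{Mat72}, a power of the polarization that depends only on $h$ is very ample and has no higher cohomology. So our varieties are fibers, over $K$-points, of one smooth family $\mathcal X\to M$ with $M$ of finite type. By Noetherian induction, it suffices to treat a dense open subset of an integral $M$.

The maximal rationally connected fibration of the generic fiber is defined over $\bC(M)$ \cite[IV.5]{Kol96}. Its base is not uniruled \cite{GHS03}, and it is birational to a hypersurface of some degree $d$. After resolving and shrinking $M$, we obtain a morphism $\widetilde{\mathcal X}\to\mathcal R$ of smooth families over $M$ with the following properties, for every point $x$ of $M$. The fiber $\widetilde{\mathcal X}_x$ is birational to $\mathcal X_x$. The fiber $\mathcal R_x$ has degree at most $d$, and it meets the open subset over which $\widetilde{\mathcal X}\to\mathcal R$ is smooth.

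Uniruledness and rational connectedness are invariant in smooth families \cite[IV.1.10, IV.3.11]{Kol96}. So $\mathcal R_x$ is not uniruled, and the general fiber of $\widetilde{\mathcal X}_x\to\mathcal R_x$ is rationally connected. These two properties characterize the rational quotient.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:families}]
The rational quotient of a smooth family over $V$ is smoothly dominated on $V$, by the family itself. Its dimension is at most $\deg h$, and its degree is bounded by Lemma~\ref{lem:quotient}. A quotient of dimension zero is $\Spec K$. To the others we apply Theorem~\ref{thm:height}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:general}]
There is an integer $j$, depending only on $r$, such that the $j$-th pluricanonical map of every smooth $r$-dimensional variety of general type is birational onto its image \cite{HM06,Tak06}. This map is defined over the ground field, and its image has degree at most $j^rv$. A general linear projection over $K$ maps the image birationally onto a hypersurface of degree at most $j^rv$. Varieties of general type have good minimal models \cite{BCHM10}, so Theorem~\ref{thm:height} applies.
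\end{proof}

\section{Appendix: Examples on the hypotheses}\label{sec:appendix}

\begin{example}[Polarizations are not bounded]\label{ex:pol}
Blow up the base points of a general pencil of plane quartics, and let $U\to V$ be the smooth part of the resulting fibration. It is not isotrivial. Let $E_1$ and $E_2$ be two exceptional curves. The polarizations
\[
\sL_j=\omega_{U/V}(jE_1-jE_2),\qquad j\in\bZ,
\]
are numerically equivalent on the fibers, so they have the same Hilbert polynomial. All members of the pencil are irreducible. Hence the N\'eron--Tate self-pairing of $\sL_j\otimes\omega_{U/V}^{-1}$ is $-(jE_1-jE_2)^2=2j^2$. This number is an invariant of the polarized generic fiber, and it is bounded in any polarized family of finite type. So the pairs $(U,\sL_j)$ are not bounded, even birationally.
\end{example}

\begin{example}[Isomorphism classes are not bounded]\label{ex:iso}
Let $Y$ be a minimal surface of general type that contains a smooth rational curve $R$. Blow up $Y\times\bP^1$ along the graph of a morphism $\bP^1\to R$ of degree $j$. These smooth families over $\bP^1$ have polarizations with a Hilbert polynomial independent of $j$. Each family determines its graph up to the finite automorphism group of $Y$. So the families are unbounded up to isomorphism, although they are all birationally trivial.
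\end{example}

\begin{example}[The degree must be bounded over $K$]\label{ex:degree}
Let $C$ be a curve of positive genus, and for each $j$ let $C_j\to C$ be a connected \'etale $\bZ/j$-cover. Let $E$ be an elliptic curve that is not an isogeny factor of the Jacobian of any $C_j$. Let $\bZ/j$ act on $E$ through translation by a point $\tau$ of order $j$. Then $(C_j\times E)/(\bZ/j)\to C$ is a smooth family with all fibers isomorphic to $E$.

Summation along a multisection of degree $i$ gives a morphism $C_j\to E$ under which the generator of $\bZ/j$ corresponds to translation by $i\tau$. This morphism is constant, so $j$ divides $i$. The members of a birationally bounded set have multisections of bounded degree. These families are therefore birationally unbounded.
\end{example}

\begin{example}[Uniruled varieties must be excluded from Theorem~\ref{thm:height}]
A smooth cubic surface over $\bC(\bP^1)$ has a rational point by Tsen's theorem, and is therefore unirational \cite{Kol02}. So it is smoothly dominated on $\bP^1$. Cubic surfaces of Picard number one are birational only if they are isomorphic, by the theorem of Segre and Manin \cite{Man86}. Over $\bC(\bP^1)$ they depend on arbitrarily many complex parameters, so they are birationally unbounded.
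\end{example}

\begin{thebibliography}{BCHM10}

\bibitem[AK00]{AK00} D.~Abramovich and K.~Karu, \emph{Weak semistable reduction in characteristic 0}, Invent. Math. \textbf{139} (2000), 241--273.

\bibitem[Ara71]{Ara71} S.~Ju.~Arakelov, \emph{Families of algebraic curves with fixed degeneracies}, Math. USSR-Izv. \textbf{5} (1971), 1277--1302.

\bibitem[AT24]{AT24} K.~Ascher and B.~Taji, \emph{Boundedness results for families of non-canonically polarized projective varieties}, arXiv preprint (2024).

\bibitem[BCHM10]{BCHM10} C.~Birkar, P.~Cascini, C.~D.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem[BDPP13]{BDPP13} S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013), 201--248.

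\bibitem[BV00]{BV00} E.~Bedulev and E.~Viehweg, \emph{On the Shafarevich conjecture for surfaces of general type over function fields}, Invent. Math. \textbf{139} (2000), 603--615.

\bibitem[DLSZ]{DLSZ} Y.~Deng, S.~Lu, R.~Sun and K.~Zuo, \emph{Picard theorems for moduli spaces of polarized varieties}, arXiv:1911.02973.

\bibitem[GHS03]{GHS03} T.~Graber, J.~Harris and J.~Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 57--67.

\bibitem[GMS03]{GMS03} S.~Garibaldi, A.~Merkurjev and J.-P.~Serre, \emph{Cohomological invariants in Galois cohomology}, Univ. Lecture Ser. 28, Amer. Math. Soc., 2003.

\bibitem[Han88]{Han88} M.~Hanamura, \emph{Structure of birational automorphism groups, I: non-uniruled varieties}, Invent. Math. \textbf{93} (1988), 383--403.

\bibitem[HJL26]{HJL26} Hu, Ji and Liu, \emph{Log abundance via pluricanonical nonvanishing}, arXiv:2612.25116.

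\bibitem[HM06]{HM06} C.~D.~Hacon and J.~McKernan, \emph{Boundedness of pluricanonical maps of varieties of general type}, Invent. Math. \textbf{166} (2006), 1--25.

\bibitem[HMX18]{HMX18} C.~D.~Hacon, J.~McKernan and C.~Xu, \emph{Boundedness of moduli of varieties of general type}, J. Eur. Math. Soc. \textbf{20} (2018), 865--901.

\bibitem[Kaw85]{Kaw85} Y.~Kawamata, \emph{Minimal models and the Kodaira dimension of algebraic fiber spaces}, J. Reine Angew. Math. \textbf{363} (1985), 1--46.

\bibitem[KL10]{KL10} S.~J.~Kov\'acs and M.~Lieblich, \emph{Boundedness of families of canonically polarized manifolds: a higher dimensional analogue of Shafarevich's conjecture}, Ann. of Math. \textbf{172} (2010), 1719--1748; erratum, \textbf{173} (2011), 585--617.

\bibitem[Kol86]{Kol86} J.~Koll\'ar, \emph{Higher direct images of dualizing sheaves I}, Ann. of Math. \textbf{123} (1986), 11--42.

\bibitem[Kol96]{Kol96} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

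\bibitem[Kol02]{Kol02} J.~Koll\'ar, \emph{Unirationality of cubic hypersurfaces}, J. Inst. Math. Jussieu \textbf{1} (2002), 467--476.

\bibitem[KT24]{KT24} S.~J.~Kov\'acs and B.~Taji, \emph{Arakelov inequalities in higher dimensions}, J. Reine Angew. Math. \textbf{806} (2024), 115--145.

\bibitem[Man86]{Man86} Yu.~I.~Manin, \emph{Cubic forms}, 2nd ed., North-Holland, 1986.

\bibitem[Mat72]{Mat72} T.~Matsusaka, \emph{Polarized varieties with a given Hilbert polynomial}, Amer. J. Math. \textbf{94} (1972), 1027--1077.

\bibitem[OAI26]{OAI26} OpenAI, \emph{Log abundance in characteristic zero}, preprint (2026), github.com/openai/math.

\bibitem[Par68]{Par68} A.~N.~Parshin, \emph{Algebraic curves over function fields I}, Math. USSR-Izv. \textbf{2} (1968), 1145--1170.

\bibitem[PS17]{PS17} M.~Popa and C.~Schnell, \emph{Viehweg's hyperbolicity conjecture for families with maximal variation}, Invent. Math. \textbf{208} (2017), 677--713.

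\bibitem[She26]{She26} J.~Shentu, \emph{Geometric Shafarevich boundedness conjecture for families of polarized varieties}, arXiv:2605.09847.

\bibitem[Ste77]{Ste77} J.~H.~M.~Steenbrink, \emph{Mixed Hodge structure on the vanishing cohomology}, Real and complex singularities (Oslo, 1976), Sijthoff and Noordhoff, 1977, 525--563.

\bibitem[Tak06]{Tak06} S.~Takayama, \emph{Pluricanonical systems on algebraic varieties of general type}, Invent. Math. \textbf{165} (2006), 551--587.

\bibitem[Vie83]{Vie83} E.~Viehweg, \emph{Weak positivity and the additivity of the Kodaira dimension, II: the local Torelli map}, Classification of algebraic and analytic manifolds (Katata, 1982), Progr. Math. 39, Birkh\"auser, 1983, 567--589.

\bibitem[VZ01]{VZ01} E.~Viehweg and K.~Zuo, \emph{On the isotriviality of families of projective manifolds over curves}, J. Algebraic Geom. \textbf{10} (2001), 781--799.

\bibitem[Zuo00]{Zuo00} K.~Zuo, \emph{On the negativity of kernels of Kodaira--Spencer maps on Hodge bundles and applications}, Asian J. Math. \textbf{4} (2000), 279--301.

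\end{thebibliography}

\end{document}
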